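\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Gib}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Emp}{\mathcal{R}}
\newcommand{\env}{\mathfrak{m}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\var}{var}

\title{Gradient Kawasaki Dynamics for Every Finite-Range Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

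\begin{document}

\begin{abstract}
We construct, for every finite-range interaction on $\Z^d$ and at every temperature, a reversible nearest-neighbour exclusion process which satisfies the gradient condition exactly. The rates are explicit, bounded and uniformly positive, and their dependence on distant sites decays exponentially. Inhomogeneous interactions are allowed, and in this generality no faster decay is possible. Adding a uniform field of any strength gives a driven lattice gas which carries a current and leaves all the Gibbs measures invariant. This applies in particular to the Ising model in dimension $d\geq2$. We also derive the hydrodynamic equation $\partial_t\rho=\Delta\Phi(\rho)$ and its weakly driven version, with $\Phi$ given explicitly by the pressure. No mixing assumption is made, so the result covers phase coexistence, frustrated interactions and spin glasses with bounded couplings.
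\end{abstract}

\maketitle

\section{Introduction}

\subsection{Scientific context}
In a Kawasaki dynamics, particles jump to empty neighbouring sites of $\Z^d$ with rates which satisfy detailed balance for a Hamiltonian $H$. Many choices of rates are compatible with the same $H$. A choice is said to be of \emph{gradient type} if the instantaneous current across the bond $\{0,e_i\}$ has the form
\begin{equation}\label{eq:gradient}
j_i=h_i-\tau_{e_i}h_i,\qquad i=1,\dots,d,
\end{equation}
where $\tau_x$ is the shift. This identity has two well-known consequences. The first is that the transport coefficients are static averages, so that the hydrodynamic limit is accessible to the entropy method of \cite{GPV}. The second was observed by Katz, Lebowitz and Spohn \cite{KLS}: the Gibbs measures remain stationary when a uniform field is switched on. One then knows the steady states of a current-carrying system exactly; see also \cite[Section 2.5]{BDGJL}.

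This leads to a question which goes back to \cite{KLS} and \cite[Part II, Section 2.4]{Spohn}: \emph{given $H$, are there rates of gradient type?} In dimension one the answer is positive. Rates for the Ising chain were found in \cite{KLS}, the hydrodynamics of one-dimensional gradient models was derived in \cite{FHU}, and Nagahata \cite{Nagahata} constructed gradient rates for every translation invariant interaction of finite range on $\Z$. In dimension $d\geq2$ we know of no such construction, even for the nearest-neighbour Ising model at high temperature, and even if the rates may depend weakly on distant sites.

For want of such models, both subjects have developed along other lines. The hydrodynamic limit of interacting lattice gases was obtained by Varadhan and Yau \cite{VY} with the non-gradient method, under mixing conditions which exclude phase transitions. Site disorder was treated in \cite{FM,Quastel}, for particles which interact only by exclusion. The resulting coefficients are given by variational formulas, and for the Ising gas they are still studied by approximation and simulation \cite{HBSP}. For continuous spins of Ginzburg--Landau type, where the gradient condition is automatic, Rezakhanlou \cite{Rez} was able to include phase transitions.

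For driven gases, Asselah \cite{Asselah} proved that if one translation invariant steady state is a Gibbs measure, then all of them are mixtures of Gibbs measures; see also \cite{ELS}. This does not say which interactions can occur. De Carlo and Gabrielli \cite{DG} built irreversible exchange dynamics preserving a prescribed Gibbs measure in two dimensions. They do so by rotating particles around plaquettes, which produces no net drift.

\subsection{Construction of the models}
We answer the question positively for every finite-range interaction, in every dimension, within the class of rates whose dependence on distant sites decays exponentially. The construction is not perturbative and has three steps.

Let $R$ be such that sites at distance at least $R$ do not interact, and look at every $R$-th site of a lattice line. Mark each of these sites, independently, with the Metropolis probability of flipping it. Under any Gibbs measure, given the marks and all the other occupation variables, the marked sites carry independent Bernoulli variables. Their parameter is
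\begin{equation}\label{eq:theta}
\theta=\theta(\lambda)=\frac{e^\lambda}{1+e^\lambda},
\end{equation}
where $\lambda$ is the chemical potential. It depends neither on the interaction nor on the phase. Extracting a Bernoulli part from a random variable is a classical device, see for instance \cite{AGKW}.

Next, run the totally asymmetric exclusion process on the marked sites and average over the marks. This preserves the Gibbs measures, but it involves jumps of all lengths $kR$, with weights which decay geometrically in $k$.

Finally, replace each long jump by a sequence of nearest-neighbour jumps \emph{in the same direction}, along which the energy changes by a bounded amount. In the language of flows on the configuration space, used in \cite{DG}, this does not change the divergence. We obtain a totally asymmetric nearest-neighbour process which preserves the Gibbs measures. Together with its time reversal, it gives rates satisfying \eqref{eq:gradient}.

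The rates are thus a series of finite-range reversible rates with growing range, which on a torus is cut at a level depending on the volume. Truncated series of this kind were used by Gon\c calves, Nahum and Simon \cite{GNS} to produce non-polynomial diffusion coefficients for Bernoulli measures. There every term is a gradient model. Here the gradient property comes from a cancellation between the terms.

\subsection{Main results and strategy}
Theorem \ref{th:gradient} states the gradient property. It also shows that $h_i$ has mean $\theta$, and that the jump rates have mean $\theta(1-\theta)$, under \emph{every} Gibbs measure with chemical potential $\lambda$. Theorem \ref{th:driven} identifies steady states of the driven gas and computes their current. Theorem \ref{th:hydro} is the hydrodynamic limit in a weak field $E$:
\begin{equation}\label{eq:PDE}
\partial_t\rho=\Delta\Phi(\rho)-E\cdot\nabla\sigma(\rho),\qquad \sigma=\Phi(1-\Phi),
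\end{equation}
where $\Phi(\rho)$ is the value of $\theta$ which corresponds to the density $\rho$.

The last proof follows the entropy method. As in \cite{Rez}, we only need to know that the local equilibria are Gibbs measures, and not which ones, because the relevant averages do not depend on the phase. The marked sites are useful here too. They yield a short proof of a long-exchange estimate of the type found by Spohn and Yau \cite{SY}. They also allow us to verify the Gibbs property directly on small macroscopic boxes, without separate one-block and two-blocks estimates.

\subsection{Scope and possible extensions}
Our rates are in general not of finite range. Proposition \ref{prop:sharp} shows that this cannot be avoided in the class of interactions considered here: for a field taking two values, no gradient rates have faster than exponential decay. We do not address whether a particular translation invariant interaction has gradient rates of strictly finite range. Our theorems concern the rates constructed below, and say nothing about the Metropolis exchange rates. Natural next steps are the Euler limit of the driven gas and the treatment of hard-core interactions.

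\subsection{Outline of the paper}
Section \ref{sec:models} contains the construction and the statements. The gradient property and the invariance of the Gibbs measures are proved in Section \ref{sec:gradient}. The hydrodynamic limit is proved in Section \ref{sec:hydro}, using estimates from Section \ref{sec:replacement}. Appendix \ref{app:aux} treats the function $\Phi$ and the optimality of the decay. Appendix \ref{app:PDE} gives uniqueness for \eqref{eq:PDE}.

\section{Microscopic models and Main Results}\label{sec:models}

Let $d\geq1$, let $|x|$ be the maximum norm, and put $\Lambda_n=\{0,\dots,n-1\}^d$. Particle configurations are elements $\eta$ of $\Omega=\{0,1\}^{\Z^d}$. We write $\eta^x$ for the configuration flipped at $x$, and $\eta^{x,y}$ for the one with the values at $x$ and $y$ exchanged. We set $\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$.

To include inhomogeneous interactions, we fix a compact metric space $S$ and call $\omega\in S^{\Z^d}$ an \emph{environment}. The environment does not evolve, and it is usually omitted from the notation. Translation invariant models correspond to the case where $S$ is a single point. The shifts act on $\X=S^{\Z^d}\times\Omega$ by $\tau_x\omega(y)=\omega(x+y)$ and $\tau_x\eta(y)=\eta(x+y)$, and on functions by $\tau_xf=f\circ\tau_x$. The letters $C$ and $\kappa$ denote positive constants which may change from line to line.

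\begin{Def}[Exponential locality]
For a continuous $f:\X\to\R$, let $\var_nf$ be the largest difference between the values of $f$ at two points which agree on $\{|x|\leq n\}$. We say that $f$ is \emph{local} if $\var_nf=0$ for some $n$, and \emph{exponentially local} if $\var_nf\leq Ce^{-\kappa n}$ for all $n$.
\end{Def}

\subsection{Gibbs measures and exchange rates}

\begin{Def}[Interaction]
An \emph{interaction} is a continuous function $U:\X\to\R$ which depends only on the coordinates in $\Lambda_R$, for some integer $R\geq1$. Its Hamiltonian is the formal sum $H=\sum_x\tau_xU$. The inverse temperature is included in $U$.
\end{Def}

\begin{Ex}\label{ex:ising}
Let $s=2\eta-1$. The Ising model is given by $U=-\beta\sum_is(0)s(e_i)$, with $R=2$. If $S\subset\R^{d+1}$ and $U=-\omega_0(0)s(0)-\sum_i\omega_i(0)s(0)s(e_i)$, we obtain the random field and Edwards--Anderson models with bounded disorder.
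\end{Ex}

Put $K=1+2R^d\|U\|_\infty$ and $\delta=e^{-K}$. Changing $m$ occupation variables changes $H$, or any partial sum of it, by at most $mK$. Define
\[
p_x(\eta)=\min\big\{1,e^{H(\eta)-H(\eta^x)}\big\},\qquad q_x=1-p_x .
\]
The function $p_x$ takes values in $[\delta,1]$ and depends only on the sites at distance less than $R$ from $x$. Moreover $e^{-H}p_x$ is unchanged by a flip at $x$, in the sense that
\begin{equation}\label{eq:flip}
e^{H(\eta)-H(\eta^x)}p_x(\eta^x)=p_x(\eta).
\end{equation}

\begin{Def}[Gibbs measures]
For $\theta=\theta(\lambda)$ as in \eqref{eq:theta}, let $\Gib_\theta(\omega)$ be the set of infinite-volume Gibbs measures on $\Omega$ for $H(\omega,\cdot)-\lambda\sum_x\eta(x)$. The sets $\Gib_0(\omega)$ and $\Gib_1(\omega)$ consist of the Dirac masses at the empty and at the full configuration, respectively.
\end{Def}

We use two forms of the Gibbs property. First, $\mu\in\Gib_\theta(\omega)$ if and only if
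\begin{equation}\label{eq:G1}
\mu\big(f\,p_x\,(\eta(x)-\theta)\big)=0\quad\text{for all $x$ and all local $f$ not depending on $\eta(x)$.}
\end{equation}
This is clear for $\theta\in\{0,1\}$. Otherwise, by \eqref{eq:flip}, it says that the single-site conditional probabilities are the Gibbs ones, which characterizes Gibbs measures \cite[Theorem 1.33]{Georgii}.

Second, for a finite set $A$ write $\eta\sim_A\xi$ if the two configurations agree outside $A$ and have the same number of particles in $A$. Conditioning on the outside of $A$ gives, for $\mu\in\Gib_\theta(\omega)$ and bounded measurable $F$,
\begin{equation}\label{eq:G2}
\int\mu(\rmd\xi)\sum_{\eta\sim_A\xi}e^{H(\xi)-H(\eta)}F(\eta,\xi)=\int\mu(\rmd\eta)\sum_{\xi\sim_A\eta}F(\eta,\xi).
\end{equation}

\begin{Def}[Reversible rates]\label{def:rates}
A pair of \emph{reversible rates} on the bond $\{x,y\}$ consists of continuous functions $c^+,c^-\geq0$ on $\X$ such that $c^+$ vanishes unless $\eta(x)=1$ and $\eta(y)=0$, and
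\begin{equation}\label{eq:DB}
c^-(\eta)=e^{H(\eta)-H(\eta^{x,y})}c^+(\eta^{x,y}).
\end{equation}
They are the rates of the jumps $x\to y$ and $y\to x$, and $c^+-c^-$ is the \emph{current}.
\end{Def}

For such a pair, \eqref{eq:G2} gives the integration by parts formula
\begin{equation}\label{eq:IBP}
\mu\big(f\,(c^+-c^-)\big)=-\mu\big(c^+\nabla_{x,y}f\big)=\mu\big(c^-\nabla_{x,y}f\big),\qquad\mu\in\Gib_\theta(\omega).
\end{equation}

\subsection{The gradient model}\label{sec:construction}
The directions are treated separately. In this subsection we fix $i$, drop it from the notation, and write $n$ for the site $ne_i$.

\subsubsection{Marked sites}
Given $\eta$, mark each site $x$ independently with probability $p_x(\eta)$. The marks serve only to interpret the following products:
\begin{equation}\label{eq:rk}
r_k=p_0\Big(\prod_{l=1}^{k-1}q_{lR}\Big)p_{kR}\quad(k\geq1),\qquad
w_k=\Big(\prod_{l=0}^{k-1}q_{lR}\Big)p_{kR}\quad(k\geq0).
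\end{equation}
Thus $r_k$ is the probability that $0$ and $kR$ are consecutive marked sites of $R\Z$, and $w_k$ is the probability that $kR$ is the first marked site among $0,R,2R,\dots$. We have $r_k\leq(1-\delta)^{k-1}$, $w_k\leq(1-\delta)^k$ and $\sum_kw_k=1$.

The only factor of $r_k$ which depends on $\eta(0)$ is $p_0$, and the only one which depends on $\eta(kR)$ is $p_{kR}$. Hence \eqref{eq:flip} gives
\begin{equation}\label{eq:rksym}
e^{H(\eta)-H(\eta^{0,kR})}r_k(\eta^{0,kR})=r_k(\eta).
\end{equation}

\begin{Lemma}[Two summation rules]\label{lem:sums}
Let $g=\sum_{k\geq0}w_k\,\eta(kR)$. Then
\begin{equation}\label{eq:sums}
\sum_{k\geq1}r_k\,\big(\eta(0)-\eta(kR)\big)=g-\tau_Rg
\qquad\text{and}\qquad
\sum_{k\geq1}\sum_{b=0}^{kR-1}\tau_{-b}r_k=R .
\end{equation}
\end{Lemma}

\begin{proof}
Since $r_k=p_0\,\tau_Rw_{k-1}$, the first sum equals $p_0(\eta(0)-\tau_Rg)$. This is $g-\tau_Rg$, because $g=p_0\eta(0)+q_0\tau_Rg$. The second sum is the expected number of pairs $u\leq0<v$ which are consecutive marked sites of the same residue class modulo $R$. Almost surely each of the $R$ classes contains exactly one such pair.
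\end{proof}

\subsubsection{Routes}

\begin{Def}[Admissible routes]
Let $n\geq1$, $\eta(0)=1$ and $\eta(n)=0$. A \emph{route} for $(\eta,n)$ is a sequence $\eta=\xi_0,\xi_1,\dots,\xi_n=\eta^{0,n}$ in which each step moves a particle from a site $b$ to the empty site $b+1$, and each $b\in\{0,\dots,n-1\}$ is used exactly once. The route is \emph{admissible} if every $\xi_l$ differs from $\eta$ in at most $R+3$ sites.
\end{Def}

\begin{Lemma}[Existence of routes]\label{lem:routes}\hfill
\begin{enumerate}
\item[(i)] If $\eta(0)=1$ and $\eta(n)=0$, there is a route for $(\eta,n)$ whose configurations all differ from $\eta$ in at most $4$ sites. In particular this route is admissible.
\item[(ii)] If $\xi(0)=1$ and $\xi(1)=0$, there are a configuration $\eta$, differing from $\xi$ in at most $2$ sites, and an admissible route for $(\eta,R)$ which contains the step $\xi\to\xi^{0,1}$.
\end{enumerate}
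\end{Lemma}

\begin{proof}
(i) Let $y_0=0$, and let $y_1<\dots<y_m=n$ be the empty sites of $\eta$ in $\{1,\dots,n\}$. In $\eta^{0,y_l}$ the sites $y_l,\dots,y_{l+1}-1$ are occupied and $y_{l+1}$ is empty. Move these particles one step to the right, starting with the rightmost one. The result is $\eta^{0,y_{l+1}}$. In the meantime the configuration can differ from $\eta$ only at $0$, $y_l$, $y_{l+1}$ and the site just vacated. Do this for $l=0,\dots,m-1$.

(ii) All routes of length $R$ are admissible, since they involve only $R+1$ sites. If $\xi(R)=0$, take $\eta=\xi$. Make the jump $0\to1$ first and then, if $R>1$, move a particle from $1$ to $R$ as in (i). If $\xi(R)=1$, take $\eta=\xi^{1,R}$. Move a particle from $1$ to $R$ as in (i), which leads to $\xi$, and finish with the jump $0\to1$.
\end{proof}

\subsubsection{The rates}
Let $\Pi_n(\eta;\xi\to\xi')$ be the proportion of the admissible routes for $(\eta,n)$ which contain the step $\xi\to\xi'$. We set it equal to zero unless $\eta(0)=1$ and $\eta(n)=0$.

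\begin{Def}[Gradient model]\label{def:model}
For $k\geq1$ and $0\leq b<kR$, let
\begin{equation}\label{eq:a}
\begin{split}
a^+_{k,b}(\xi)&=\sum_\eta e^{H(\xi)-H(\eta)}\,r_k(\eta)\,\Pi_{kR}\big(\eta;\xi\to\xi^{b,b+1}\big),\\
a^-_{k,b}(\xi)&=\sum_\eta e^{H(\xi)-H(\eta)}\,r_k(\eta)\,\Pi_{kR}\big(\eta;\xi^{b,b+1}\to\xi\big),
\end{split}
\end{equation}
where the sums run over $\eta\sim_{\{0,\dots,kR\}}\xi$. The rates of the model on the bond $\{0,e_i\}$ and its current are
\begin{equation}\label{eq:c}
c_i^\pm=\frac1R\sum_{k\geq1}\sum_{b=0}^{kR-1}\tau_{-b}\,a^\pm_{k,b},\qquad j_i=c_i^+-c_i^- .
\end{equation}
\end{Def}

The functions $a^\pm_{k,b}$ are reversible rates on $\{b,b+1\}$. They depend only on the sites at distance less than $R$ from $\{0,\dots,kR\}$. By admissibility, at most $(kR+2)^{R+3}$ configurations $\eta$ contribute to \eqref{eq:a}, and for each of them $|H(\xi)-H(\eta)|\leq(R+3)K$. Therefore
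\begin{equation}\label{eq:abound}
0\leq a^\pm_{k,b}\leq Ck^{R+3}(1-\delta)^k,
\end{equation}
and the series \eqref{eq:c} converges uniformly.

\begin{Rem}[No interaction]
If $U=0$ and $R=1$, then $p_x\equiv1$, only $k=1$ contributes, and we recover the symmetric simple exclusion process.
\end{Rem}

\subsection{The driven dynamics}
For $\alpha\in[-1,1]^d$ and local $f$, put
\begin{equation}\label{eq:L}
\mathcal L^\alpha f=\sum_{i=1}^d\sum_{x\in\Z^d}\tau_x\big[(1+\alpha_i)c_i^++(1-\alpha_i)c_i^-\big]\,\nabla_{x,x+e_i}f .
\end{equation}
The case $\alpha=0$ is the reversible dynamics. In general the rates satisfy local detailed balance in the uniform field with components $\log\frac{1+\alpha_i}{1-\alpha_i}$, so this is a driven lattice gas in the sense of \cite{KLS}. If $\alpha_i=\pm1$, the jumps in direction $i$ are totally asymmetric. By Theorem \ref{th:gradient} below the rates are bounded and exponentially local. Hence the closure of $\mathcal L^\alpha$ generates a Feller process on $\Omega$, and $\mu$ is invariant if and only if $\mu(\mathcal L^\alpha f)=0$ for all local $f$; see \cite[Chapter I, Theorem 3.9 and Proposition 2.13]{Liggett}.

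\begin{Def}[Dynamics on the torus]
Let $N=MR$, with $M\geq3$ an integer. Let $\T_N^d=(\Z/N\Z)^d$ and $\Omega_N=\{0,1\}^{\T^d_N}$. A function on $\X$ is regarded as a function on $\Omega_N$ by evaluating it at $(\omega^N,\eta)$, where $\eta$ is extended periodically and $\omega^N$ is the periodic extension of $\omega|_{\Lambda_N}$. Put $H_N=\sum_{x\in\T_N^d}\tau_xU$, and let $\mu_N$ be the probability measure proportional to $e^{-H_N}$. Define $c_i^{\pm,N}$ and $j_i^N$ by keeping only the terms $k\leq M-1$ in \eqref{eq:c}. The generator $\mathcal L_N^\alpha$ is given by \eqref{eq:L} with these rates and with $x\in\T_N^d$.
\end{Def}

By \eqref{eq:abound},
\begin{equation}\label{eq:trunc}
\|c_i^{\pm,N}-c_i^\pm\|_\infty\leq Ce^{-\kappa N}.
\end{equation}
For $k\leq M-1$, the segment $\{0,\dots,kR\}e_i$ is at distance at least $R$ from its periodic copies, so no translate of $\Lambda_R$ meets two copies. Consequently, when the configuration is modified on the segment, the change of $H_N$ equals the change of $H$ caused by modifying a single copy. The values of $p_x$ on that copy are not affected by the other copies. It follows that \eqref{eq:flip}, and the detailed balance condition \eqref{eq:DB} for $c_i^{\pm,N}$, hold on $\Omega_N$ with $H_N$ in place of $H$.

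\subsection{Main results}

\begin{Th}[Gradient property]\label{th:gradient}
Let $U$ be any interaction, in any dimension. For each $i$, the functions $c_i^\pm$ of Definition \ref{def:model} are exponentially local reversible rates on $\{0,e_i\}$, and they have the following properties.
\begin{enumerate}
\item[(i)] They are bounded, and with $c_*=\delta^6/(R\cdot R!)$,
\[
c_i^+\geq c_*\,\eta(0)(1-\eta(e_i)),\qquad c_i^-\geq c_*\,\eta(e_i)(1-\eta(0)).
\]
The same lower bounds hold for $c_i^{\pm,N}$.
\item[(ii)] There is an exponentially local function $h_i$ such that $j_i=h_i-\tau_{e_i}h_i$ everywhere on $\X$.
\item[(iii)] For all $\omega$, $\theta\in[0,1]$, $\mu\in\Gib_\theta(\omega)$ and $x\in\Z^d$,
\[
\mu(\tau_xh_i)=\theta,\qquad\mu(\tau_xc_i^\pm)=\theta(1-\theta).
\]
\end{enumerate}
\end{Th}

\begin{Th}[Steady states of the driven gas]\label{th:driven}
Let $U$ be any interaction, $\omega$ any environment and $\alpha\in[-1,1]^d$.
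\begin{enumerate}
\item[(i)] Every $\mu\in\Gib_\theta(\omega)$ is invariant for $\mathcal L^\alpha$. Its mean current across every bond $\{x,x+e_i\}$ is $2\alpha_i\theta(1-\theta)$.
\item[(ii)] For each fixed number of particles, $\mathcal L_N^\alpha$ is irreducible, and its invariant measure is $\mu_N$ conditioned on that number.
\end{enumerate}
\end{Th}

Exponential locality cannot be improved in Theorem \ref{th:gradient}, even if the gradient condition is weakened. The next statement is proved in Appendix \ref{app:aux}.

\begin{Prop}[Optimality of the decay]\label{prop:sharp}
Let $d\geq1$, $S=\{1,2\}$ and $U=-\eta(0)\log\omega(0)$. Let $c^\pm$ be reversible rates on $\{0,e_1\}$ with $c^+>0$ whenever $\eta(0)=1$ and $\eta(e_1)=0$. Suppose that $c^+-c^-=\sum_{l=1}^d(v_l-\tau_{e_l}v_l)$ for some exponentially local functions $v_l$. Then
\[
\limsup_{n\to\infty}\,(\var_nc^+)^{1/n}>0 .
\]
\end{Prop}

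To state the hydrodynamic limit, fix a shift-invariant ergodic probability measure $\env$ on $S^{\Z^d}$. The \emph{pressure} is $P=\lim_nP_n$, where
\begin{equation}\label{eq:pressure}
P_n(\lambda)=\frac{\env\big(\log Z_n(\lambda)\big)}{n^d},\qquad
Z_n(\lambda)=\sum_{\eta\in\{0,1\}^{\Lambda_n}}\exp\Big(\lambda\sum_{x\in\Lambda_n}\eta(x)-\sum_{x:\,x+\Lambda_R\subset\Lambda_n}\tau_xU\Big).
\end{equation}
The limit exists, since cutting $\Lambda_n$ into cubes of side $m$ shows that $|P_n(\lambda)-P_m(\lambda)|\leq C_\lambda(1/m+m/n)$. The function $P$ is convex, and we write $\partial P(\lambda)$ for its subdifferential. The following lemma is also proved in Appendix \ref{app:aux}.

\begin{Lemma}[Equation of state]\label{lem:Phi}
The intervals $\partial P(\lambda)$, $\lambda\in\R$, form a partition of $(0,1)$. The function defined by
\[
\Phi(\rho)=\frac{e^\lambda}{1+e^\lambda}\quad\text{for }\rho\in\partial P(\lambda),\qquad\Phi(0)=0,\qquad\Phi(1)=1,
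\]
is non-decreasing and Lipschitz on $[0,1]$, with constant $L=R^d\delta^{-2}$.
\end{Lemma}

We put $\sigma=\Phi(1-\Phi)$ and $\T^d=(\R/\Z)^d$. The bracket $\inner{\cdot,\cdot}$ denotes both the product in $L^2(\T^d)$ and the integral of a function against a measure. Fix $T>0$ and $E\in\R^d$.

\begin{Def}[Weak solutions]\label{def:weak}
A measurable function $\rho:[0,T]\times\T^d\to[0,1]$ is a \emph{weak solution} of \eqref{eq:PDE} with initial profile $\rho^{\rm ini}$ if, for all $t\leq T$ and $G\in C^\infty(\T^d)$,
\begin{equation}\label{eq:weak}
\inner{\rho_t,G}=\inner{\rho^{\rm ini},G}+\int_0^t\big\{\inner{\Phi(\rho_s),\Delta G}+\inner{\sigma(\rho_s),E\cdot\nabla G}\big\}\,\rmd s .
\end{equation}
\end{Def}

For $N\geq|E|$, let $(\eta_t)$ be the process on $\Omega_N$ with generator $N^2\mathcal L_N^{E/(2N)}$. Its empirical measure is $\pi_t^N=N^{-d}\sum_x\eta_t(x)\delta_{x/N}$. Limits in $N$ are taken along multiples of $R$.

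\begin{Th}[Hydrodynamic limit]\label{th:hydro}
Let $U$ be any interaction. For $\env$-almost every $\omega$ the following holds. Let $\rho^{\rm ini}:\T^d\to[0,1]$ be measurable, and suppose that $\inner{\pi_0^N,G}\to\inner{\rho^{\rm ini},G}$ in probability for every $G\in C(\T^d)$. Then, for every such $G$,
\[
\sup_{t\leq T}\big|\inner{\pi_t^N,G}-\inner{\rho_t,G}\big|\xrightarrow[N\to\infty]{}0\quad\text{in probability},
\]
where $\rho$ is the unique weak solution of \eqref{eq:PDE} with initial profile $\rho^{\rm ini}$.
\end{Th}

\begin{Rem}[The Ising model below the critical temperature]
Take the Ising model of Example \ref{ex:ising} with $d\geq2$ and $\beta>\beta_c$, and let $m_*$ be the spontaneous magnetization. By Theorem \ref{th:driven}, the plus state, the minus state and every other Gibbs measure at $\lambda=0$ are steady states of the driven gas. They all carry the current $\alpha/2$. The function $\Phi$ equals $1/2$ on $\partial P(0)=[\frac{1-m_*}2,\frac{1+m_*}2]$, so that for $E=0$ equation \eqref{eq:PDE} is the enthalpy form of a two-phase Stefan problem. Theorem \ref{th:hydro} allows initial profiles with values inside this interval.
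\end{Rem}

\section{Proof of Theorems \ref{th:gradient} and \ref{th:driven}}\label{sec:gradient}

\subsection{The gradient property}
We use again the one-dimensional notation of Subsection \ref{sec:construction}, and put $j_{k,b}=a^+_{k,b}-a^-_{k,b}$. The first observation is that the intermediate configurations of a route do not contribute to the total current.

\begin{Lemma}[Cancellation along routes]\label{lem:cancel}
For every $k\geq1$,
\[
\sum_{b=0}^{kR-1}j_{k,b}(\xi)=r_k(\xi)\big(\xi(0)-\xi(kR)\big).
\]
\end{Lemma}

\begin{proof}
Let $n=kR$. In any route for $(\eta,n)$, the number of steps which leave $\xi$ minus the number of steps which enter $\xi$ is $\mathbf 1_{\xi=\eta}-\mathbf 1_{\xi=\eta^{0,n}}$. By \eqref{eq:a}, the sum in the statement is therefore
\[
r_k(\xi)\,\xi(0)(1-\xi(n))-e^{H(\xi)-H(\xi^{0,n})}r_k(\xi^{0,n})\,\xi(n)(1-\xi(0)).
\]
We conclude with \eqref{eq:rksym}.
\end{proof}

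\begin{proof}[Proof of Theorem \ref{th:gradient}]
Each pair $\tau_{-b}a^\pm_{k,b}$ is a pair of reversible rates on $\{0,1\}$, hence so is $c^\pm$. Define
\begin{equation}\label{eq:h}
h=\frac1R\sum_{s=0}^{R-1}\tau_sg+\frac1R\sum_{k\geq1}\sum_{b=1}^{kR-1}\sum_{s=1}^{b}\tau_{-s}\,j_{k,b}.
\end{equation}
Expand $g$ into its series. By \eqref{eq:abound}, the terms of index $k$ in \eqref{eq:c} and \eqref{eq:h} have norms which add up to at most $Ck^{R+5}(1-\delta)^k$. They depend only on the sites in $\{|x|\leq(k+2)R\}$. Thus $c^\pm$ and $h$ are bounded and exponentially local.

(i) Let $\xi(0)=1$ and $\xi(1)=0$, and keep in $a^+_{1,0}(\xi)$ only the configuration $\eta$ given by Lemma \ref{lem:routes}(ii). We have $e^{H(\xi)-H(\eta)}\geq\delta^2$ and $r_1(\eta)\geq\delta^2$, and there are at most $R!$ routes for $(\eta,R)$. Hence $a^+_{1,0}(\xi)\geq\delta^4/R!$. By \eqref{eq:DB}, $a^-_{1,0}(\xi^{0,1})\geq\delta^6/R!$. These terms are present in both $c^\pm$ and $c^{\pm,N}$.

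(ii) Use the identities
\[
\tau_{-b}=1+(1-\tau_1)\sum_{s=1}^b\tau_{-s},\qquad 1-\tau_R=(1-\tau_1)\sum_{s=0}^{R-1}\tau_s .
\]
By Lemmas \ref{lem:cancel} and \ref{lem:sums} we have $\sum_{k,b}j_{k,b}=(1-\tau_R)g$. Therefore
\[
Rj=\sum_{k,b}\tau_{-b}j_{k,b}=(1-\tau_R)g+(1-\tau_1)\sum_{k,b}\sum_{s=1}^b\tau_{-s}j_{k,b}=R\,(1-\tau_1)h .
\]

(iii) The shift $\tau_x$ maps $\Gib_\theta(\omega)$ onto $\Gib_\theta(\tau_x\omega)$, so each identity below holds for all translates. By \eqref{eq:G1} at the site $kR$, and by \eqref{eq:IBP},
\begin{equation}\label{eq:orth}
\mu\big(f\,w_k\,(\eta(kR)-\theta)\big)=0\qquad\text{and}\qquad\mu(f\,j_{k,b})=0
\end{equation}
for every local $f$ which does not depend on $\eta(0),\dots,\eta(kR)$. Since $\sum_kw_k=1$, the function $R(h-\theta)$ is a norm-convergent series of translates of $w_k(\eta(kR)-\theta)$ and $j_{k,b}$. Taking $f=1$ gives $\mu(h)=\theta$.

Each route uses the bond $\{b,b+1\}$ exactly once. Applying \eqref{eq:G2} to \eqref{eq:a}, and then \eqref{eq:G1} at the sites $0$ and $kR$, we obtain
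\[
\mu(a^\pm_{k,b})=\mu\big(r_k\,\eta(0)(1-\eta(kR))\big)=\theta(1-\theta)\,\mu(r_k).
\]
Hence $\mu(c^\pm)=\theta(1-\theta)R^{-1}\sum_{k,b}\mu(\tau_{-b}r_k)$. By \eqref{eq:sums}, this equals $\theta(1-\theta)$.
\end{proof}

\subsection{Invariance of the Gibbs measures}

\begin{proof}[Proof of Theorem \ref{th:driven}]
(i) Let $\mu\in\Gib_\theta(\omega)$ and let $f$ be local. By \eqref{eq:IBP},
\begin{equation}\label{eq:stat}
\mu(\mathcal L^\alpha f)=-2\sum_{i=1}^d\alpha_i\sum_x\mu(f\,\tau_xj_i),
\end{equation}
and only finitely many terms on the right are non-zero. We claim that
\begin{equation}\label{eq:far}
\mu(f\,\tau_yh_i)\longrightarrow\theta\,\mu(f)\qquad\text{as }|y|\to\infty .
\end{equation}
Indeed, by \eqref{eq:orth}, each term of the series for $\tau_y(h_i-\theta)$ is orthogonal to $f$ once $|y|$ is large enough, and the series converges in norm, uniformly in $y$. No mixing property of $\mu$ is involved here.

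Now sum along a line in direction $e_i$. By the gradient property and \eqref{eq:far},
\[
\sum_{t=-n}^{n-1}\mu(f\,\tau_{x+te_i}j_i)=\mu(f\,\tau_{x-ne_i}h_i)-\mu(f\,\tau_{x+ne_i}h_i)\xrightarrow[n\to\infty]{}0 .
\]
So \eqref{eq:stat} vanishes and $\mu$ is invariant. The mean current is $\mu(\tau_x[(1+\alpha_i)c_i^+-(1-\alpha_i)c_i^-])$, which equals $2\alpha_i\theta(1-\theta)$ by Theorem \ref{th:gradient}(iii).

(ii) Detailed balance on the torus gives \eqref{eq:stat} for $\mu_N$, $\mathcal L_N^\alpha$ and $j_i^N$. By Lemma \ref{lem:cancel}, with $r_k$ taken in direction $i$,
\[
R\sum_{x\in\T_N^d}\tau_xj_i^N=\sum_{x\in\T_N^d}\sum_{k=1}^{M-1}\tau_xr_k\,\big(\eta(x)-\eta(x+kRe_i)\big).
\]
Split the torus into the cycles $\{x+lRe_i:\ l\in\Z/M\Z\}$. The contribution of one cycle is the expectation, over the marks, of $\sum(\eta(u)-\eta(v))$. Here $u$ runs over the marked sites of the cycle and $v$ is the next marked site. This sum is zero for every choice of marks. Hence $\mu_N$ is invariant.

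Since $\mu_N$ is invariant and charges every configuration, all states are recurrent. So every allowed jump can be undone by a sequence of allowed jumps. By Theorem \ref{th:gradient}(i), every nearest-neighbour exchange is allowed in at least one direction. Thus all configurations with the same number of particles communicate.
\end{proof}

\section{Proof of Theorem \ref{th:hydro}}\label{sec:hydro}

We show that the laws of the empirical measures are tight and that their limit points are supported on weak solutions. Uniqueness of weak solutions then identifies the limit.

From now on we fix an environment $\omega$ such that
\begin{equation}\label{eq:generic}
\frac1{N^d}\sum_{x\in\T_N^d}\psi(\tau_x\omega^N)\longrightarrow\env(\psi)\quad\text{for every local function $\psi$ of the environment.}
\end{equation}
Almost every $\omega$ has this property, by the ergodic theorem and the separability of $C(S^{\Z^d})$. The periodization affects only $O(N^{d-1})$ terms of the sum.

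\subsection{Tightness}
For $G\in C^\infty(\T^d)$,
\[
N^2\mathcal L_N^{E/(2N)}\inner{\pi^N,G}=N^{2-d}\sum_{i,x}\big[G(\tfrac{x+e_i}N)-G(\tfrac xN)\big]\,\tau_x\Big[j_i^N+\frac{E_i}{2N}\big(c_i^{+,N}+c_i^{-,N}\big)\Big].
\]
We remove the truncation by \eqref{eq:trunc}, apply the gradient property and sum by parts. With $\bar c_i=(c_i^++c_i^-)/2$, Dynkin's formula becomes
\begin{equation}\label{eq:dynkin}
\inner{\pi_t^N,G}=\inner{\pi_0^N,G}+\int_0^t\frac1{N^d}\sum_{i,x}\big[\partial_i^2G(\tfrac xN)\,\tau_xh_i+E_i\,\partial_iG(\tfrac xN)\,\tau_x\bar c_i\big](\eta_s)\,\rmd s+\mathcal M_t^N+O(1/N).
\end{equation}
Here $\mathcal M^N$ is a martingale, and the error is uniform in $t\leq T$. The total jump rate is at most $CN^{d+2}$, and each jump changes $\inner{\pi^N,G}$ by at most $CN^{-d-1}$. By Doob's inequality, $\mathbb E\sup_{t\leq T}|\mathcal M_t^N|^2\leq CN^{-d}$.

The integrand in \eqref{eq:dynkin} is bounded uniformly in $N$. So $\inner{\pi^N_\cdot,G}$ is the sum of a uniformly Lipschitz process and a process which tends to zero uniformly, in probability. The space of positive measures on $\T^d$ of mass at most one is compact. It follows that the laws of $\pi^N$ are tight in the Skorokhod space, and that every limit point is supported on continuous paths; see \cite[Chapter 4]{KL}. By the exclusion rule, these paths have the form $\pi_t=\rho_t(u)\,\rmd u$ with $0\leq\rho_t\leq1$. By assumption, $\rho_0=\rho^{\rm ini}$.

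\subsection{Characterization of limit points}

\begin{Def}[Empirical field]
For $\eta\in\Omega_N$, $x\in\T_N^d$ and $\ell\leq N/4$, let $\Emp_x^\ell$ be the probability measure on $\X$ given by
\[
\Emp_x^\ell(f)=\frac1{\ell^d}\sum_{y\in x+\Lambda_\ell}\tau_yf(\omega^N,\eta).
\]
\end{Def}

For a probability measure $\nu$ on $\X$, write $\rho(\nu)=\nu(\eta(0))$ and
\begin{equation}\label{eq:W}
\mathcal W(\nu)=\sum_{i=1}^d\Big(\big|\nu(h_i)-\Phi(\rho(\nu))\big|+\big|\nu(\bar c_i)-\sigma(\rho(\nu))\big|\Big).
\end{equation}
The function $\mathcal W$ is bounded and weakly continuous. We prove in Lemma \ref{lem:replacement} that
\begin{equation}\label{eq:replacement}
\lim_{\eps\to0}\limsup_{N\to\infty}\ \mathbb E\int_0^T\frac1{N^d}\sum_{x\in\T_N^d}\mathcal W\big(\Emp_x^{\lfloor\eps N\rfloor}\big)(\eta_s)\,\rmd s=0 .
\end{equation}

Let $\mathbb Q$ be a limit point, fix $t$ and $G$, and take $\ell=\lfloor\eps N\rfloor$. Since $G$ is smooth, we may replace $\tau_xh_i$ and $\tau_x\bar c_i$ in \eqref{eq:dynkin} by $\Emp_x^\ell(h_i)$ and $\Emp_x^\ell(\bar c_i)$, at a cost $O(\eps)$. By \eqref{eq:replacement}, these may in turn be replaced by $\Phi$ and $\sigma$ evaluated at $\rho(\Emp_x^\ell)$.

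For a measure $\pi$ on $\T^d$, put $\pi^\eps(u)=\min\{1,\eps^{-d}\pi(u+[0,\eps)^d)\}$. If $|u-x/N|\leq1/N$, then $\rho(\Emp_x^\ell)=(\pi^N)^\eps(u)+O(1/\ell)$. Consider the functional
\[
F_\eps(\pi)=\Big|\inner{\pi_t,G}-\inner{\pi_0,G}-\int_0^t\big\{\inner{\Phi(\pi_s^\eps),\Delta G}+\inner{\sigma(\pi_s^\eps),E\cdot\nabla G}\big\}\,\rmd s\Big| .
\]
We have shown that $\lim_{\eps\to0}\limsup_N\mathbb EF_\eps(\pi^N)=0$. The functional $F_\eps$ is bounded, and it is continuous at every continuous path of absolutely continuous measures. Hence $\mathbb Q(F_\eps)\to0$ as $\eps\to0$.

By Lebesgue's differentiation theorem, $\pi_s^\eps\to\rho_s$ almost everywhere. So \eqref{eq:weak} holds $\mathbb Q$-almost surely for the chosen $t$ and $G$. Taking countable dense sets of times and of test functions, and using the continuity of the paths, we conclude that $\mathbb Q$ is supported on weak solutions.

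By Lemma \ref{lem:unique} there is only one weak solution. Thus $\pi^N$ converges in law to a deterministic continuous path, and this implies the uniform convergence in probability stated in Theorem \ref{th:hydro}. \qed

\section{Replacement Lemmas}\label{sec:replacement}

\subsection{Dirichlet forms}
For $F:\Omega_N\to\R$, define
\[
D_{x,y}(F)=\mu_N\big((\nabla_{x,y}F)^2\big),\qquad\D_z(F)=\sum_{x\in\T_N^d}D_{x,x+z}(F),\qquad\D(F)=\sum_{i=1}^d\D_{e_i}(F).
\]
Let $\varphi_t$ be the density of the law of $\eta_t$ with respect to $\mu_N$, and let $\varphi=T^{-1}\int_0^T\varphi_t\,\rmd t$.

\begin{Lemma}[Entropy production]\label{lem:entropy}
We have $\D(\sqrt\varphi)\leq CN^{d-2}$.
\end{Lemma}

\begin{proof}
Consider a finite Markov chain with rates $Q(\eta,\eta')$ and a positive invariant measure $\mu$. Its relative entropy with respect to $\mu$ decreases at a rate at least
\[
\sum_{\eta\neq\eta'}\mu(\eta)Q(\eta,\eta')\big(\sqrt{\varphi_t(\eta')}-\sqrt{\varphi_t(\eta)}\big)^2,
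\]
see \cite[Appendix 1, Theorem 9.2]{KL}. By Theorem \ref{th:driven}(ii) we may take $\mu=\mu_N$. By Theorem \ref{th:gradient}(i), and since $N\geq|E|$, every nearest-neighbour jump has rate at least $N^2c_*/2$. The initial entropy is at most $(\log2+2\|U\|_\infty)N^d$. Hence $\int_0^T\D(\sqrt{\varphi_t})\,\rmd t\leq CN^{d-2}$. We conclude by the convexity of $\varphi\mapsto\D(\sqrt\varphi)$.
\end{proof}

The next estimate is of the type proved in \cite{SY}. We derive it from the exchangeability of the marked sites.

\begin{Lemma}[Long exchanges]\label{lem:moving}
For all $F:\Omega_N\to\R$ and $|z|\leq N/4$, we have $\D_z(F)\leq C|z|^2\,\D(F)$. The constant depends only on $d$, $R$ and $K$.
\end{Lemma}

\begin{proof}
We omit $F$ from the notation.

\emph{Step 1: reduction to one direction.} For distinct sites, the transposition $(x\,y')$ equals $(x\,y)(y\,y')(x\,y)$. Changing three occupation variables multiplies $\mu_N$ by at most $e^{3K}$. Hence $\D_{z+z'}\leq C(\D_z+\D_{z'})$. Also $\D_{-z}=\D_z$. Every $z$ is a sum of at most $dR$ vectors of the form $\pm e_i$ or $\pm nRe_i$ with $nR\leq|z|$. It is therefore enough to treat $z=nRe$, with $e=e_i$ and $n\geq1$.

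\emph{Step 2: a crude bound.} For $1\leq m\leq N/4$ we claim that
\begin{equation}\label{eq:crude}
\D_{me}\leq Cm^6\,\D_e .
\end{equation}
At the cost of a factor $1+e^{2K}$, we may restrict the sum defining $D_{x,x+me}$ to configurations with $\eta(x)=1$ and $\eta(x+me)=0$. Telescope along the route of Lemma \ref{lem:routes}(i). The Cauchy--Schwarz inequality gives a factor $m$. Each configuration $\xi$ of the route satisfies $\mu_N(\eta)\leq e^{4K}\mu_N(\xi)$, and a given $\xi$ arises from at most $(m+2)^4$ configurations $\eta$. Thus
\[
D_{x,x+me}\leq Cm^5\sum_{b=0}^{m-1}D_{x+be,x+(b+1)e}.
\]
Summing over $x$ proves \eqref{eq:crude}.

\emph{Step 3: conditioning on the marks.} Let $x_l=x+lRe$ for $0\leq l\leq n$. For a set $A\subset\{0,\dots,n\}$ which contains $0$ and $n$, put
\[
W_A(\eta)=\mu_N(\eta)\prod_{l\in A}p_{x_l}(\eta)\prod_{l\notin A}q_{x_l}(\eta).
\]
By \eqref{eq:flip}, $W_A$ does not depend on the variables $\eta(x_l)$, $l\in A$. The transposition $(x_0\,x_n)$ is a product of at most $2n$ transpositions $(x_l\,x_{l'})$, where $l<l'$ are consecutive elements of $A$. Each of them occurs at most twice, and all of them preserve $W_A$. Therefore
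\[
\sum_\eta W_A\,(\nabla_{x_0,x_n}F)^2\leq4n\sum_{\substack{l<l'\\\text{consecutive in }A}}\ \sum_\eta W_A\,(\nabla_{x_l,x_{l'}}F)^2 .
\]
Now sum over $A$. On the left, $\sum_AW_A=\mu_Np_{x_0}p_{x_n}\geq\delta^2\mu_N$. On the right, the sum of $W_A$ over the sets in which $l$ and $l'$ are consecutive is at most $(1-\delta)^{l'-l-1}\mu_N$. Summing also over $x$ and using \eqref{eq:crude}, we get
\[
\delta^2\,\D_{nRe}\leq4n^2\sum_{k=1}^n(1-\delta)^{k-1}\D_{kRe}\leq Cn^2\,\D_e .\qedhere
\]
\end{proof}

\subsection{The empirical field is almost Gibbsian}
Let $\mathcal F$ be the set of local functions on $\X$ which do not depend on $\eta(0)$. For $f\in\mathcal F$ and a probability measure $\nu$ on $\X$, put
\[
V_f(\nu)=\nu\big(fp_0\,\eta(0)\big)\,\nu(p_0)-\nu(fp_0)\,\nu\big(p_0\,\eta(0)\big).
\]
This quantity measures the failure of \eqref{eq:G1} without reference to the value of $\theta$.

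\begin{Lemma}[Identification of local equilibria]\label{lem:static}
Let $\nu$ be a shift-invariant probability measure on $\X$ with first marginal $\env$. If $V_f(\nu)=0$ for all $f\in\mathcal F$, then $\mathcal W(\nu)=0$.
\end{Lemma}

\begin{proof}
Let $\theta=\nu(p_0\eta(0))/\nu(p_0)\in[0,1]$. The assumption says that $\nu(fp_0(\eta(0)-\theta))=0$ for all $f\in\mathcal F$. Take for $f$ the product of a function of $\omega$ and a cylinder indicator in $\eta$, and use shift invariance. We find that the conditional law $\nu^\omega$ of $\eta$ given $\omega$ satisfies \eqref{eq:G1} for $\env$-almost every $\omega$. So $\nu^\omega\in\Gib_\theta(\omega)$, and Theorem \ref{th:gradient}(iii) gives $\nu(h_i)=\theta$ and $\nu(\bar c_i)=\theta(1-\theta)$.

It remains to check that $\theta=\Phi(\rho(\nu))$. This is clear if $\theta\in\{0,1\}$, so let $\theta=\theta(\lambda)$. Let $\mathcal N$ be the number of particles in $\Lambda_n$, and let $t\in\R$. A boundary condition changes the energy in $\Lambda_n$ by at most $Cn^{d-1}$. Jensen's inequality and the Gibbs property therefore give
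\[
t\,\nu^\omega(\mathcal N)\leq\log\nu^\omega\big(e^{t\mathcal N}\big)\leq\log Z_n(\lambda+t)-\log Z_n(\lambda)+Cn^{d-1}.
\]
Integrate over $\omega$, divide by $n^d$ and let $n\to\infty$. We obtain $t\rho(\nu)\leq P(\lambda+t)-P(\lambda)$ for all $t$, that is, $\rho(\nu)\in\partial P(\lambda)$.
\end{proof}

\begin{Lemma}[Approximate Gibbs property]\label{lem:defect}
For each $f\in\mathcal F$ there is a constant $C_f$ such that, for all $\ell\leq N/4$,
\[
\frac1{N^d}\sum_{x\in\T_N^d}\mu_N\big(\varphi\,V_f(\Emp_x^\ell)^2\big)\leq C_f\Big(\frac1{\ell^d}+\frac\ell N\Big).
\]
\end{Lemma}

\begin{proof}
Fix $x$ and write $V=V_f(\Emp_x^\ell)$. This is a bounded function of $\eta$, and $|\nabla_{y,z}V|\leq C_f\ell^{-d}$ for all $y$ and $z$. By definition,
\[
V=\frac1{\ell^{2d}}\sum_{y,z\in x+\Lambda_\ell}B_{y,z},\qquad B_{y,z}=(\tau_yf)\,p_y\,p_z\,\big(\eta(y)-\eta(z)\big).
\]
Suppose that $|y-z|$ exceeds both $R$ and the range of $f$. Then, by \eqref{eq:flip}, the function $\mu_N(\tau_yf)p_yp_z$ depends neither on $\eta(y)$ nor on $\eta(z)$. So $\mu_NB_{y,z}$ changes sign under $\eta\mapsto\eta^{y,z}$, and
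\[
\big|\mu_N(\varphi VB_{y,z})\big|=\tfrac12\big|\mu_N\big(B_{y,z}\nabla_{y,z}(\varphi V)\big)\big|\leq C_f\,\mu_N\big(|\nabla_{y,z}\varphi|\big)+C_f\,\ell^{-d}.
\]
Since $\mu_N(\varphi(\eta^{y,z}))\leq e^{2K}$, the Cauchy--Schwarz inequality gives $\mu_N(|\nabla_{y,z}\varphi|)\leq CD_{y,z}(\sqrt\varphi)^{1/2}$. The remaining pairs $(y,z)$ form a proportion at most $C_f\ell^{-d}$ of all pairs. Averaging over $y$, $z$ and $x$, we bound the left-hand side of the statement by
\[
\frac{C_f}{\ell^d}+C_f\max_{|z|\leq\ell}\Big(\frac{\D_z(\sqrt\varphi)}{N^d}\Big)^{1/2}.
\]
By Lemmas \ref{lem:entropy} and \ref{lem:moving}, the maximum is at most $C\ell/N$.
\end{proof}

\begin{Lemma}[Replacement]\label{lem:replacement}
The limit \eqref{eq:replacement} holds.
\end{Lemma}

\begin{proof}
By a diagonal argument, it suffices to show that the expectation in \eqref{eq:replacement}, with $\ell$ in place of $\lfloor\eps N\rfloor$, tends to zero along every sequence of pairs $(N,\ell)$ such that $\ell\to\infty$ and $\ell/N\to0$.

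Let $\Gamma_N$ be the law of $\Emp_x^\ell$ when $x$ is uniform in $\T_N^d$ and $\eta$ is independent of $x$ with law $\varphi\mu_N$. The expectation in question equals $T\int\mathcal W\,\rmd\Gamma_N$. The space of probability measures on $\X$ is compact, so we may assume that $\Gamma_N$ converges weakly to some $\Gamma$. We check that $\Gamma$-almost every $\nu$ satisfies the three assumptions of Lemma \ref{lem:static}. By separability, it is enough to consider one test function at a time.

First, $|\Emp_x^\ell(\tau_{e_i}f-f)|\leq2\|f\|_\infty/\ell$ for every continuous $f$. So $\nu$ is shift invariant.

Second, let $\psi$ be a local function of the environment, and put $\psi_m=m^{-d}\sum_{y\in\Lambda_m}\tau_y\psi$. Then
\[
|\Emp_x^\ell(\psi)-\env(\psi)|\leq\Emp_x^\ell\big(|\psi_m-\env(\psi)|\big)+C\|\psi\|_\infty\,m/\ell .
\]
Averaging over $x$ and using \eqref{eq:generic}, we get $\int|\nu(\psi)-\env(\psi)|\,\Gamma(\rmd\nu)\leq\env(|\psi_m-\env(\psi)|)$. By ergodicity, the right-hand side vanishes as $m\to\infty$. So the first marginal of $\nu$ is $\env$.

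Third, $V_f$ is weakly continuous, so Lemma \ref{lem:defect} gives $\int V_f^2\,\rmd\Gamma=0$ for every $f\in\mathcal F$.

Lemma \ref{lem:static} now yields $\int\mathcal W\,\rmd\Gamma=0$. Since $\mathcal W$ is bounded and continuous, $\int\mathcal W\,\rmd\Gamma_N\to0$.
\end{proof}

\appendix

\section{Auxiliary results}\label{app:aux}

\begin{proof}[Proof of Lemma \ref{lem:Phi}]
Write $\theta=\theta(\lambda)$, and consider the finite-volume measure with partition function $Z_n(\lambda)$. Let $a$ be the conditional probability that a given site is occupied, given all the other sites. Then $a/(1-a)\in[\delta e^\lambda,e^\lambda/\delta]$, and hence
\begin{equation}\label{eq:odds}
\delta\theta\leq a\leq\theta/\delta,\qquad\delta(1-\theta)\leq1-a\leq(1-\theta)/\delta .
\end{equation}
The mean density $P_n'(\lambda)$ satisfies the same bounds. Integrating in $\lambda$ and passing to the limit, we see that every element of $\partial P(\lambda)$ satisfies them too. The union of the subdifferentials of a finite convex function on $\R$ is an interval. By \eqref{eq:odds}, this interval is $(0,1)$.

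The occupation variables in $\Lambda_n\cap R\Z^d$ are conditionally independent given the others, and there are at least $(n/R)^d$ of them. By \eqref{eq:odds}, the variance of the number of particles is at least $(n/R)^d\delta^2\theta(1-\theta)$. Thus $P_n''\geq L^{-1}\theta'(\lambda)$, and so $P(\lambda)-L^{-1}\log(1+e^\lambda)$ is convex. For $\lambda_1<\lambda_2$, $\rho_1\in\partial P(\lambda_1)$ and $\rho_2\in\partial P(\lambda_2)$, this gives
\[
\rho_2-\rho_1\geq L^{-1}\big(\theta(\lambda_2)-\theta(\lambda_1)\big)>0 .
\]
Therefore the subdifferentials are disjoint, and $\Phi$ is non-decreasing and $L$-Lipschitz on $(0,1)$. Continuity at $0$ and $1$ follows from \eqref{eq:odds}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
For $z>0$, let $\mu_z^\omega$ be the following product measure. A site $x$ of the axis $\Z e_1$ is occupied with probability $z\omega(x)/(1+z\omega(x))$, and all other sites are empty. Put $J(z,\omega)=\mu_z^\omega(c^+)>0$. This is a continuous function of $\omega$.

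\emph{Step 1: $J$ takes the same value in the two constant environments.} Let $j=c^+-c^-$ and $f=\eta(0)-\mu_z^\omega(\eta(0))$. If $x$ is not on the axis, then $\tau_xj=0$ almost surely. For bonds of the axis, \eqref{eq:IBP} holds under $\mu_z^\omega$. Hence, for $n\geq1$,
\[
\sum_{|x|\leq n}\mu_z^\omega(f\,\tau_xj)=J(z,\omega)-J(z,\tau_{-e_1}\omega).
\]
By assumption, the left-hand side telescopes to $O(n^{d-1})$ terms of the form $\pm\mu_z^\omega(f\,\tau_yv_l)$ with $|y|\geq n$. By independence, each of them is bounded by $\var_{n-1}v_l$. Letting $n\to\infty$, we see that $J(z,\cdot)$ is invariant under $\tau_{e_1}$. Apply this to the environment which equals $1$ on $\{x_1<0\}$ and $2$ elsewhere, and shift it to infinity in both directions. We obtain $J(z,\mathbf 1)=J(z,\mathbf 2)$, where $\mathbf 1$ and $\mathbf 2$ are the constant environments.

\emph{Step 2: analytic continuation.} For $s\in\{1,2\}$, let $F_s(\rho)$ be the mean of $c^+$ in the constant environment $s$, when the axis carries independent Bernoulli variables of parameter $\rho$ and the other sites are empty. With $\rho=z/(1+z)$, Step 1 reads
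\begin{equation}\label{eq:mobius}
F_1(\rho)=F_2\Big(\frac{2\rho}{1+\rho}\Big),\qquad0<\rho<1 .
\end{equation}
Suppose that $(\var_nc^+)^{1/n}\to0$. Let $u_n$ be the value of $c^+$ after all particles outside $\{|x|\leq n\}$ are removed. The mean of $u_{n+1}-u_n$ is a polynomial in $\rho$. For complex $\rho$, its modulus is at most $(|\rho|+|1-\rho|)^{2n+3}\var_nc^+$. Hence $F_1$ and $F_2$ extend to entire functions, and \eqref{eq:mobius} holds for all complex $\rho\neq-1$. Then $F_1(\rho)\to F_2(2)$ as $|\rho|\to\infty$, so $F_1$ is constant by Liouville's theorem. This is impossible, since $F_1(0)=0$ and $F_1>0$ on $(0,1)$.
\end{proof}

\section{PDE results}\label{app:PDE}

\begin{Lemma}[Uniqueness]\label{lem:unique}
For each initial profile there is at most one weak solution in the sense of Definition \ref{def:weak}.
\end{Lemma}

\begin{proof}
We use the classical $H^{-1}$ estimate. Let $\rho$ and $\rho'$ be two solutions, and put
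\[
w=\rho-\rho',\qquad A=\Phi(\rho)-\Phi(\rho'),\qquad B=\sigma(\rho)-\sigma(\rho').
\]
We have $|B|\leq|A|$, and $A^2\leq L\,wA$ by Lemma \ref{lem:Phi}. Testing \eqref{eq:weak} with $e^{-\mathrm ik\cdot u}$, $k\in2\pi\Z^d$, gives
\[
\widehat w_t(k)=-\int_0^t\big\{\|k\|^2\widehat A_s(k)+\mathrm i(E\cdot k)\widehat B_s(k)\big\}\,\rmd s,
\]
where $\|\cdot\|$ is the Euclidean norm. In particular $\widehat w_t(0)=0$. Let $Y_t=\sum_{k\neq0}\|k\|^{-2}|\widehat w_t(k)|^2$. By Parseval's identity and the Cauchy--Schwarz inequality,
\begin{align*}
Y_t&\leq\int_0^t\Big\{-2\inner{w_s,A_s}+2\|E\|\sqrt{Y_s}\,\|B_s\|_{L^2}\Big\}\,\rmd s\\
&\leq\int_0^t\Big\{-\frac2L\|A_s\|_{L^2}^2+2\|E\|\sqrt{Y_s}\,\|A_s\|_{L^2}\Big\}\,\rmd s\leq\frac{L\|E\|^2}2\int_0^tY_s\,\rmd s .
\end{align*}
Gronwall's inequality gives $Y\equiv0$. Hence $w_t=0$ almost everywhere, for every $t$.
\end{proof}

\end{document}
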